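# Z-measures as the Gibbs states of a two-component log-gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every Jack parameter $\theta>0$, the limit z-measures arise from the Laguerre ensemble by analytic continuation in the number of particles. We characterize them in terms of statistical mechanics. Consider the log-gas with charges $1$ on the positive half-line and charges $-1/\theta$ on the negative half-line. We prove that its Gibbs states with infinitely many particles of both signs are exactly the mixtures of the z-measures of the principal and complementary series. Under a mild summability condition, the remaining pure states form the degenerate series.

We also prove a zero-one law and the pairwise singularity of the nondegenerate z-measures, and we determine their conditional distributions. These behave differently for rational and irrational $\theta$. For rational $\theta$ we obtain the equation of state of the gas in closed form.

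**Contents**

Introduction
1. Z-measures and Gibbs states
2. Loop equations
3. The Gibbs property
4. Solutions of the loop equations
5. Zero-one law and disjointness
6. Charge rigidity and the equation of state

References

## Introduction

The limit z-measures are laws of random particle configurations on $\mathbb R\setminus\{0\}$. They depend on $\theta>0$ and on two further parameters $z,z'$. For $\theta=1$ they describe the decomposition of the generalized regular representations of the infinite symmetric group [KOV]. For general $\theta$ they were introduced by Kerov [Ke] and studied by Borodin and Olshanski [BO], whose guiding idea was an analogy with the log-gas at $\beta=2\theta$.

The analogy is literal for $z=N\theta$, where one gets the $N$-particle Laguerre ensemble. The principal and complementary series are obtained from this case by analytic continuation of moments. They have infinitely many particles and no joint density, and for general $\theta$ no group is known to produce them.

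In this paper we turn the analogy into a characterization. We define a log-gas with two kinds of particles. Its definition contains $\theta$ and one real parameter $u$. It does not involve partitions, Jack functions, or the product $zz'$.

The main result, Theorem 1.4, classifies the Gibbs states of this gas. The pure states with infinitely many particles of both signs are the z-measures of the principal and complementary series with $z+z'=u$. No symmetry, moment or density assumption is made. Thus the list of admissible pairs $(z,z')$, which was found from positivity conditions on Young diagrams, is the list of phases of one gas. To our knowledge this is new even for $\theta=1$.

The second result (Theorems 5.1 and 5.2) is a zero-one law, together with an extension to all $\theta$ of the disjointness theorem of [KOV].

The third result (Theorem 6.3) gives the full conditional law of the particles in a window. For irrational $\theta$, the outside configuration determines the number of particles of each sign. For rational $\theta$ it determines only their total charge. Neutral clusters can then be created, with an activity that we compute.

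For $\theta=1$ the z-measures are determinantal [BO2]. In that case quasi-invariance and rigidity of the charge were proved by Bufetov and Qiu [BQ]. Palm measures that shift $z,z'$ appear on the lattice in [BuO]. For the one-component gas with general $\beta$, the Gibbs property of $\mathrm{Sine}_\beta$ is due to [DHLM]. Uniqueness, tail triviality and a characterization by loop equations are treated in the recent papers [As], [AS], [BH]. The charges $1$ and $-1/\theta$ are familiar from deformed Calogero–Moser systems [SV]. We borrow continuation in the number of particles from the work of Borodin and Olshanski, a choice of test function from [BMP], and a likelihood ratio argument from [KOV].

In §1 we give the definitions and state the main theorem. In §2 we show that the z-measures satisfy loop equations, and in §3 we compare these equations with the Gibbs property. In §4 we find all their solutions. The key point is that positivity of the Jack functions forces the Laplace transform of the total mass to be completely monotone in the *logarithm* of its argument. Sections 5 and 6 contain the other results.

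## 1. Z-measures and Gibbs states

Fix $\theta>0$. Let $\widetilde\Omega$ be the set of triples $\omega=(\alpha,\beta,\delta)$ such that
$$\alpha_1\ge\alpha_2\ge\dots\ge0,\qquad \beta_1\ge\beta_2\ge\dots\ge0,\qquad \gamma:=\delta-\sum(\alpha_i+\beta_i)\ge0 .$$
In the product topology the sets $\{\delta\le R\}$ are compact. Put $\Omega=\{\delta=1\}$.

The *particles* of $\omega$ are the nonzero numbers among the $\alpha_i$ and the $-\theta\beta_i$. The *charge* of a particle is $q(x)=1$ for $x>0$ and $q(x)=-1/\theta$ for $x<0$. When particles are moved, added or removed, $\gamma$ is kept fixed. We encode $\omega$ by the positive measure
$$\nu=\gamma\,\mathrm{Dirac}_0+\sum_{x\in\omega}q(x)\,x\,\mathrm{Dirac}_x ,$$
which has mass $\delta$ and is supported in $[-\theta\delta,\delta]$. We write $\langle f\rangle=\int f\,d\nu$.

Setting $p_k(\omega)=\langle x^{k-1}\rangle$ realizes the algebra $\Lambda$ of symmetric functions as an algebra of continuous functions on $\widetilde\Omega$ that separates points. Let $P_\lambda$ be the Jack functions with parameter $\theta$. We use three standard facts ([KOO] and the branching rule [Ma, Ch. VI]):

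- $P_\lambda(\omega)\ge0$ for all $\omega$.
- $P_\lambda(\omega)>0$ if $\omega$ has at least $\ell(\lambda)$ positive particles.
- $P_\lambda(\omega)=0$ if $\gamma=0$, $\omega$ has $m$ positive and $n$ negative particles, and $\lambda$ contains the box $(m+1,n+1)$.

The content of the box $(i,j)$ is $c=(j-1)-(i-1)\theta$. Put $u=z+z'$, $t=zz'/\theta$, and
$$\Pi_\lambda(t)=\prod_{\square\in\lambda}(z+c)(z'+c)=\prod_{\square\in\lambda}(\theta t+uc+c^2),\qquad H'(\lambda)=\prod_{(i,j)\in\lambda}\bigl(\lambda_i-j+(\lambda_j'-i+1)\theta\bigr).$$
For real $u$, the set of *admissible* parameters is
$$T_u=\{t\in\mathbb R:\ \Pi_\lambda(t)\ge0\text{ for all }\lambda\}.$$
It lies in $[0,\infty)$ and contains $[u^2/4\theta,\infty)$.

We call $t$, or $(z,z')$, *nondegenerate* if all $\Pi_\lambda(t)$ are positive. By [BO, Proposition 1.2] this happens in two cases:

- $z'=\bar z$ and $z\notin\mathbb Z_{\le0}+\theta\mathbb Z_{\ge0}$ (the principal series);
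- $\theta$ is rational and $z,z'$ lie between the same two consecutive points of $\mathbb Z+\theta\mathbb Z$ (the complementary series).

The other admissible parameters are called *degenerate*.

**Proposition 1.1** ([Ke], [KOO]; see [BO, §1]). *For $t\in T_u$ there is a probability measure $M_{u,t}$ on $\widetilde\Omega$ with*
$$\int P_\lambda\,dM_{u,t}=\frac{\Pi_\lambda(t)}{H'(\lambda)}.\tag{1.1}$$
*For $t=0$ it is concentrated at $\delta=0$. For $t>0$, the variable $\delta$ has the gamma distribution with parameter $t$ and is independent of $\omega/\delta\in\Omega$. For $z=N\theta$ and $z'>(N-1)\theta$, the measure is the Laguerre ensemble of $N$ positive particles, with density proportional to*
$$\prod_{i<j}|x_i-x_j|^{2\theta}\prod_i x_i^{z'-(N-1)\theta-1}e^{-x_i}.$$
*Interchanging $\alpha$ and $\beta$ replaces $(z,z',\theta)$ by $(-z/\theta,-z'/\theta,1/\theta)$.*

These are the lifted z-measures of [BO]. We also denote them by $M[z,z']$, and we denote the law of $\omega/\delta$ by $\underline M[z,z']$.

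We now define the gas. For real $x\ne0$ set
$$E(\omega;x)=e^{-\gamma/x}\prod_{y\in\omega}|1-y/x|^{q(y)} .$$
This is the modulus of the "characteristic polynomial" $E_\theta(\omega;-x)$ of [BO]. For $\mathbf x=(x_1,\dots,x_k)$ with charges $q_i$ and total charge $Q=\sum q_i$, put
$$\rho_u(\mathbf x\mid\omega)=\prod_{i<j}|x_i-x_j|^{2\theta q_iq_j}\prod_i|x_i|^{q_i(u+\theta-1-2\theta Q)}\,e^{-q_ix_i}\,E(\omega;x_i)^{2\theta q_i}.\tag{1.2}$$
The pair exponent is $2\theta$ for two positive particles, $2/\theta$ for two negative ones, and $-2$ for opposite signs. For $N$ positive particles and empty $\omega$, this is the Laguerre density above. Comparing exponents gives
$$\rho_u(\mathbf x,\mathbf x'\mid\omega)=\rho_u(\mathbf x\mid\omega\cup\mathbf x')\,\rho_{u-2\theta Q}(\mathbf x'\mid\omega),\tag{1.3}$$
where $Q$ is the charge of $\mathbf x$.

A *window* is a set $W=\{a<|x|<b\}$ with $0<a<b<\infty$. Let $\omega^W$ denote $\omega$ with its finitely many particles in $W$ removed.

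**Definition 1.2.** A measure on $\widetilde\Omega$ is *Gibbs with field $u$* if the following holds for every window $W$ and all $m,n\ge0$. On the event that $W$ contains $m$ positive and $n$ negative particles $\mathbf x$, listed in increasing order, the distribution of $(\omega^W,\mathbf x)$ has the form
$$\rho_u(\mathbf x\mid\omega')\,\eta(d\omega')\,d\mathbf x$$
for some measure $\eta$. A *Gibbs state* is a Gibbs probability measure.

These are the canonical Dobrushin–Lanford–Ruelle equations. Given the outside configuration and the two particle numbers, the positions in $W$ have density proportional to (1.2).

**Definition 1.3.** A measure is *tempered* if, almost everywhere,
$$S(\omega):=\iint\frac{\nu(dx)\,\nu(dy)}{|x|+|y|}<\infty .$$
Equivalently, $\gamma=0$ and $\sum_i i(\alpha_i+\beta_i)<\infty$.

**Theorem 1.4.** *Let $\theta>0$ and $u\in\mathbb R$.*

*(i) The tempered Gibbs states with field $u$ are exactly the mixtures*
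$$\int_{T_u}M_{u,t}\,\mu(dt),\tag{1.4}$$
*where $\mu$ is a probability measure. The measure $\mu$ is unique. In particular, the extreme tempered Gibbs states are the z-measures with $z+z'=u$.*

*(ii) The Gibbs states with field $u$ that almost surely have infinitely many particles of both signs are exactly the mixtures (1.4) with $\mu$ concentrated on the principal and complementary series.*

**Remark 1.5.** There are non-tempered Gibbs states with finitely many particles of one sign, and we do not classify them. A point mass at $\alpha=\beta=0$, $\gamma>0$ is a trivial example. For $\theta=1$ and $u<1$, another comes from the reciprocals of the points of the Bessel process of index $-u$, reweighted by $e^{-\delta}$; see [Bu]. There $\alpha_i\asymp i^{-2}$, so that $S$ diverges only logarithmically.

## 2. Loop equations

For a smooth function $w$ let $w[x,y]=\frac{w(x)-w(y)}{x-y}$, with $w[x,x]=w'(x)$. Define
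$$B_w(\omega)=\theta\iint w[x,y]\,\nu(dx)\nu(dy)+\bigl\langle(1-\theta)(xw)'+(u-x)w\bigr\rangle .\tag{2.1}$$
Let $\partial_w$ denote differentiation along the motion of all particles with velocity $v(x)=x^2w(x)$. Thus
$$\partial_w\langle f\rangle=\langle xw\,(xf)'\rangle .$$
Put $\mathcal A_wF=\partial_wF+B_wF$. For $w=x^{m-1}$ with $m\ge1$, this operator preserves $\Lambda$. There it equals $\mathcal L_m-p_{m+1}$, where
$$\mathcal L_m=\sum_{k\ge1}k\,p_{k+m}\frac{\partial}{\partial p_k}+\theta\sum_{j=1}^{m-1}p_jp_{m-j}+\bigl(u+(1-\theta)m\bigr)p_m .\tag{2.2}$$
This Virasoro-type operator raises the degree by $m$.

The next lemma identifies $B_w$ with a divergence. To allow for coinciding particles, we use (1.2) with arbitrary charges $q_i$.

**Lemma 2.1.** *Let $\omega$ be obtained from $\omega'$ by adding particles at distinct points $x_1,\dots,x_k$ outside the support of $\nu_{\omega'}$, with total charge $q_i$ at $x_i$. Suppose that $w$ and $w'$ vanish on that support. Then*
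$$B_w(\omega)=\sum_i\Bigl(\Delta_i\,v'(x_i)+v(x_i)\,\partial_i\log\rho_u(\mathbf x\mid\omega')\Bigr),\qquad \Delta_i=\theta q_i^2+(1-\theta)q_i .$$
*Moreover, $\Delta_i=1$ if and only if there is a single particle at $x_i$.*

*Proof.* We have $xy\,w[x,y]=v[x,y]-v(x)/x-v(y)/y$. Hence the pairs of added particles contribute
$$2\theta\sum_{i<j}q_iq_j\,v[x_i,x_j]+\theta\sum_iq_i^2v'(x_i)-2\theta Q\sum_iq_i\frac{v(x_i)}{x_i}$$
to the double integral. Since $\partial_x\log E(\omega';x)=x^{-1}\int(x-y)^{-1}\nu_{\omega'}(dy)$, the mixed pairs contribute
$$2\theta\sum_iq_i\,v(x_i)\,\partial_x\log E(\omega';x_i).$$
The single integral equals
$$\sum_iq_i\Bigl((1-\theta)v'(x_i)+(u+\theta-1)\frac{v(x_i)}{x_i}-v(x_i)\Bigr).$$
Adding these gives the formula. Finally, $\Delta_i-1=(q_i-1)(\theta q_i+1)$. ∎

A *test function* is a function $\Phi(\langle f_1\rangle,\dots,\langle f_k\rangle)$, with smooth $\Phi$ and $f_i$, that vanishes for large $\delta$.

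**Definition 2.2.** A probability measure satisfies the *loop equations* if $\mathbb E\,\mathcal A_wF=0$ for all smooth $w$ and all test functions $F$.

**Proposition 2.3.** *Every $M_{u,t}$ satisfies the loop equations.*

*Proof.* First let $w$ be a polynomial and $F\in\Lambda$. By (1.1) and (2.2), $\mathbb E\,\mathcal A_wF$ is a polynomial in $z,z'$. For the Laguerre ensembles it vanishes, by Lemma 2.1 with $\omega'$ empty and integration by parts. Their parameters are Zariski dense, so it vanishes identically.

In particular $\mathbb E\,\mathcal A_w(g(\delta)F)=0$ for polynomial $g$. Since $\mathbb Ee^{a\delta}<\infty$ for $a<1$, this extends to $g(\delta)=e^{i\xi\delta}$ with small $\xi$. It then extends to all real $\xi$ by analytic continuation, and to $g\in C_c^\infty(\mathbb R)$ by Fourier inversion.

Now let $F$ be a test function, and choose $g\in C_c^\infty(\mathbb R)$ with $F=g(\delta)F$. On the support of $g(\delta)$, all the measures $\nu$ live on one compact interval and have bounded mass. It remains to approximate $w$, $f_i$ and $\Phi$ by polynomials in the $C^1$ norm on compact sets. ∎

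**Proposition 2.4.** *Let $G_\varepsilon=\langle(x-i\varepsilon)^{-1}\rangle$. Under $M_{u,t}$ we have $\sup_{0<\varepsilon\le1}\mathbb E|G_\varepsilon|^4<\infty$. Consequently $M_{u,t}$ is tempered.*

*Proof.* Take $w=(x-i\varepsilon)^{-1}$ and write $G=G_\varepsilon$. Then
$$B_w=-\theta G^2+(1-\theta)\langle(xw)'\rangle+(u-i\varepsilon)G-\delta .$$
We have $|xw|\le1$ and $\langle|(xw)'|\rangle=\operatorname{Im}G$, so $|\partial_w\overline G|\le|G|$.

As in [BMP], apply the loop equation to $F=\overline G^{\,2}$. The cutoff in $\delta$ can be removed because $\delta$ has all moments. We get
$$\theta\,\mathbb E|G|^4\le\bigl(|1-\theta|+|u|+1\bigr)\,\mathbb E|G|^3+\mathbb E\bigl[(\delta+2)|G|^2\bigr].$$
Hölder's inequality gives the first claim.

Since $\nu([-\varepsilon,\varepsilon])\le2\varepsilon\operatorname{Im}G_\varepsilon$, we have $\mathbb E\,\nu([-\varepsilon,\varepsilon])=O(\varepsilon)$. Hence $\gamma=0$ and $\mathbb E\langle|x|^{-1/2}\rangle<\infty$. Finally, $S\le\langle|x|^{-1/2}\rangle^2$. ∎

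## 3. The Gibbs property

**Proposition 3.1.** *A probability measure that satisfies the loop equations is a Gibbs state.*

*Proof.* Fix a window $W$ and $v\in C_c^\infty(W)$. Put $w=v/x^2$, and let $T_\tau$ move the particles by the flow $\varphi_\tau$ of $v$. Under $T_\tau$, the function $\langle f\rangle$ becomes $\langle f(\varphi_\tau)\varphi_\tau/x\rangle$. So test functions go to test functions, and
$$\mathbb E[F\circ T_\tau]-\mathbb EF=-\int_0^\tau\mathbb E\bigl[B_w\cdot F\circ T_{\tau'}\bigr]\,d\tau' .$$
Both sides are integrals of $F$ against Radon measures. Hence the identity holds for all bounded Borel $F$ that vanish for large $\delta$. Dividing by $\tau$, we obtain $\mathbb E\,\mathcal A_wF=0$ for every such $F$ that has a bounded continuous derivative along the flow.

Fix the number of distinct occupied points $x_1<\dots<x_k$ in $W$, together with their signs and multiplicities. Let $A$ be the corresponding event. On $A$, the vector $\mathbf x$ ranges over a convex open set $D$.

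Let $h\ge0$ be a bounded Borel function vanishing for large $\delta$, and let $f\in C_c^\infty(D)$. Put
$$F=\mathbf 1_A\,h(\omega^W)\,\frac{f(\mathbf x)}{\rho_u(\mathbf x\mid\omega^W)},\qquad \eta_h(f)=\mathbb EF .$$
The flow preserves $A$ and $\omega^W$. On the support of $F$, the function $\log\rho_u$ and its derivatives are bounded. So the previous paragraph applies, and Lemma 2.1 gives
$$\sum_i\eta_h\bigl(v(x_i)\,\partial_if+\Delta_i\,v'(x_i)f\bigr)=0 .$$

Let $f$ be supported in a product of disjoint closed intervals $I_1,\dots,I_k\subset W$. Choose $v$ equal to $1$ near $I_i$ and to $0$ near the other intervals. This gives $\eta_h(\partial_if)=0$. Therefore $\eta_h$ is a multiple of Lebesgue measure on $D$.

Next choose $v=x$ near $I_i$, and subtract the identity $\eta_h(\partial_i(x_if))=0$. This gives $(\Delta_i-1)\eta_h(f)=0$. So $A$ has probability zero if some multiplicity exceeds one. If all multiplicities equal one, the form of $\eta_h$ is exactly what Definition 1.2 requires. ∎

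**Proposition 3.2.** *A Gibbs state satisfies the loop equations for all $w$ that vanish near $0$. If it is tempered, it satisfies them for all $w$.*

*Proof.* Test functions vanish for large $\delta$, so we may assume that $w$ has compact support.

Suppose that $w$ vanishes near $0$, and take a window $W$ containing its support. The flow preserves $W$ and the order of the particles. We change variables by this flow in the conditional density, differentiate at time $0$, and use Lemma 2.1. This proves the first claim.

For the second claim, let $w_\varepsilon(x)=w(x)\chi(x/\varepsilon)$, where $\chi$ is smooth, vanishes on $[-1,1]$, and equals $1$ outside $[-2,2]$. The functions $w_\varepsilon$ and $xw_\varepsilon'$ are bounded uniformly in $\varepsilon$. Hence
$$|w_\varepsilon[x,y]|\le\frac{C}{|x|+|y|},\qquad |B_{w_\varepsilon}|\le C(S+\delta).$$
Differentiating $S=\sum_{x,y\in\omega}|q(x)q(y)xy|/(|x|+|y|)$ term by term gives $|\partial_{w_\varepsilon}S|\le C\delta^2$.

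Take $g\in C_c^\infty(\mathbb R)$ with $g(0)=1$. The change of variables above applies equally to $g(S/K)F$, and yields
$$\bigl|\mathbb E\bigl[g(S/K)\,\mathcal A_{w_\varepsilon}F\bigr]\bigr|\le C'/K .$$
Since $\gamma=0$ and $S<\infty$, we have $\mathcal A_{w_\varepsilon}F\to\mathcal A_wF$ almost surely. Let $\varepsilon\to0$ and then $K\to\infty$, using dominated convergence both times. ∎

The next statement uses the attraction between opposite charges.

**Proposition 3.3.** *A Gibbs state that almost surely has infinitely many particles of both signs is tempered.*

*Proof.* Let $N_\pm(\varepsilon)$ be the number of particles of sign $\pm$ with $|x|\ge\varepsilon$. We must show that $\gamma=0$ and $\int_0^\infty(N_++N_-)^2\,d\varepsilon<\infty$.

*Step 1: the mixed term.* Let $\psi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Apply Proposition 3.2 to $w(x)=\psi(x/\varepsilon)$ and $F=g(\delta)$, where $g\ge0$ has compact support.

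All terms other than the double integral are bounded uniformly in $\varepsilon$, and $w[x,y]\ge0$. For $x>0\ge y$ we have $w[x,y]\to1/(x-y)$. By Fatou's lemma, almost surely,
$$\iint_{x>0\ge y}\frac{\nu(dx)\nu(dy)}{x-y}<\infty .$$
Each positive particle contributes $\gamma$ to the part of this integral with $y=0$. Hence $\gamma=0$. The part with $y<0$ is comparable to $\sum_{x>0>y}\min(|x|,|y|)$, where $x,y$ run over the particles. Thus
$$\int_0^\infty N_+(\varepsilon)N_-(\varepsilon)\,d\varepsilon<\infty .\tag{3.1}$$

*Step 2: comparison of $N_+$ and $N_-$.* Fix a sign. Let $N$ be its counting function, and $N'$ that of the opposite sign. Number the particles of the fixed sign so that $|x_1|>|x_2|>\cdots$. Let $\omega'$ be $\omega$ with $\mathbf x=(x_1,\dots,x_n)$ removed.

Apply Definition 1.2 and (1.3) to an exhausting sequence of windows. We see that, given $\omega'$, the vector $\mathbf x$ has density proportional to $\rho_u(\mathbf x\mid\omega')$ on the region $|x_1|>\dots>|x_n|>|x_{n+1}|$. The map $\mathbf x\mapsto2\mathbf x$ sends this region into itself. Therefore
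$$\mathbb E\,\frac{2^n\rho_u(2\mathbf x\mid\omega')}{\rho_u(\mathbf x\mid\omega')}\le1 .$$

In this ratio the powers of $2$ give at least $2^{-Cn^2}$, and the factors $e^{-q_ix_i}$ give at least $e^{-\delta}$. A particle $y\in\omega'$ of the same sign has $|y|<|x_i|$, so its interaction with $x_i$ gives a factor at least $1$. A particle of the opposite sign gives
$$\left(\frac{1+|y/x_i|}{1+|y/2x_i|}\right)^2 .$$
This is at least $1$, and it is at least $16/9$ when $|y|\ge|x_i|$. Consequently
$$\mathbb E\Bigl[e^{-\delta}\,(16/9)^{\sum_{i\le n}N'(|x_i|)}\Bigr]\le2^{Cn^2}.$$

By Markov's inequality and the Borel–Cantelli lemma, almost surely $\sum_{i\le n}N'(|x_i|)\le C'n^2$ for all large $n$. The summands are nondecreasing, so the bound with $2n$ in place of $n$ gives $N'(|x_n|)\le4C'n$. Taking $n=N(\varepsilon)+1$, we obtain
$$N'(\varepsilon)\le4C'\bigl(N(\varepsilon)+1\bigr)\quad\text{for small }\varepsilon .$$
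This holds for both signs. Hence $N_+\asymp N_-$ near $0$, and (3.1) completes the proof. ∎

## 4. Solutions of the loop equations

We need a variant of Bernstein's theorem. Statements of this kind go back to Feller [Fe]. We give a proof of the form used here.

**Lemma 4.1.** *Let $f_0,f_1,\dots$ be nonnegative smooth functions on $(0,\infty)$, each bounded near $+\infty$, with $f_k=(a_k-\partial)f_{k-1}$ for real $a_k$. Suppose that $b\ge0$ and that $a_k\le b$ for infinitely many $k$. Then*
$$f_0(y)=\int e^{-ty}\mu(dt)$$
*for a positive measure $\mu$ on $[-b,\infty)$.*

*Proof.* Let $\mathcal C_N$ be the cone of smooth functions $f$ with $(b-\partial)^jf\ge0$ for $0\le j\le N$. Suppose that $f_k\in\mathcal C_N$.

The function $e^{-a_ky}f_{k-1}(y)$ decreases to a limit $d\ge0$. Hence
$$f_{k-1}(y)=d\,e^{a_ky}+\int_0^\infty e^{-a_kh}f_k(y+h)\,dh .$$
If $a_k>0$, then $d=0$ by boundedness. If $a_k\le0$, then $e^{a_ky}\in\mathcal C_N$. The inequalities defining $\mathcal C_N$, read in the sense of distributions, are preserved by translations and by convergent positive integrals. So $f_{k-1}\in\mathcal C_N$.

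If moreover $a_k\le b$, then $(b-\partial)f_{k-1}=f_k+(b-a_k)f_{k-1}$ lies in $\mathcal C_N$. In that case $f_{k-1}\in\mathcal C_{N+1}$.

All $f_k$ belong to $\mathcal C_0$. Descending from large $k$, we find that $f_0\in\mathcal C_N$ for every $N$. Thus $e^{-by}f_0(y)$ is completely monotone, and Bernstein's theorem applies. ∎

**Theorem 4.2.** *Every probability measure that satisfies the loop equations has the form (1.4), with a unique $\mu$.*

*Proof.* For $F\in\Lambda$ homogeneous of degree $n$, and for $y>0$, set
$$Z_F(y)=e^{ny}\,\mathbb E\bigl[F\,e^{(1-e^y)\delta}\bigr],\qquad Z=Z_1 .$$
Since $|F|\le C\delta^n$, these functions are smooth, and $|Z_F(y)|\le C'(1-e^{-y})^{-n}$.

*Step 1: reduction to $Z$.* By dominated convergence, the loop equation with $w=x^{m-1}$ applies to $Fe^{(1-e^y)\delta}$. Since $\partial_w\delta=p_{m+1}$, it reads
$$\mathbb E\bigl[(\mathcal L_mF-e^yp_{m+1}F)\,e^{(1-e^y)\delta}\bigr]=0 .$$
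Together with differentiation in $y$, this gives
$$Z_{p_{m+1}F}=Z_{\mathcal L_mF}\quad(m\ge1),\qquad Z_{p_1F}=(n-\partial)Z_F .$$
Both relations lower the degree. By induction, $Z_F=\pi_F(-\partial)Z$ for a polynomial $\pi_F$ that depends on $F$, $u$ and $\theta$, but not on the measure.

We identify $\pi_F$ using Proposition 2.3. For the measure $M_{u,t}$, the gamma law of $\delta$ gives $Z_F(y)=e^{-ty}\int F\,dM_{u,t}$. Since $T_u$ is infinite, (1.1) determines $\pi_{P_\lambda}$. Hence for *every* solution of the loop equations,
$$\Pi_\lambda(-\partial)Z=H'(\lambda)\,Z_{P_\lambda}\ge0 .\tag{4.1}$$

*Step 2: complete monotonicity.* Fix $\lambda$. Add boxes to it one at a time so as to exhaust the quadrant, obtaining diagrams $\lambda=\lambda^0\subset\lambda^1\subset\cdots$. Let $c_k$ be the content of the $k$th added box, and put
$$f_k=\theta^{-k}\,\Pi_{\lambda^k}(-\partial)Z,\qquad a_k=c_k(c_k+u)/\theta .$$
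Then $f_k=(a_k-\partial)f_{k-1}$. By (4.1), each $f_k$ is nonnegative and bounded near $+\infty$.

Every row of the quadrant contains a box with $0\le c<1$. So Lemma 4.1 applies with $b=(1+|u|)/\theta$. We conclude that each $\Pi_\lambda(-\partial)Z$ is the Laplace transform of a positive measure.

*Step 3: identification.* Taking $\lambda=\varnothing$, write $Z(y)=\int e^{-ty}\mu(dt)$. Then $\Pi_\lambda(-\partial)Z$ is the Laplace transform of $\Pi_\lambda(t)\mu(dt)$. By uniqueness of Laplace transforms, all these measures are positive. Therefore $\mu$ is concentrated on $T_u$. Its mass is $Z(0+)=1$.

The mixture (1.4) built from this $\mu$ has the same functions $Z_{P_\lambda}$ as the given measure, by (4.1). The functions $P_\lambda e^{-\varepsilon\delta}$ with $\varepsilon>0$ span a dense subalgebra of $C_0(\widetilde\Omega)$. So the two measures coincide. Finally, $\mu$ is determined by $Z$. ∎

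*Proof of Theorem 1.4(i).* By Propositions 2.3, 2.4 and 3.1, each $M_{u,t}$ is a tempered Gibbs state, and hence so is every mixture. The converse and the uniqueness follow from Proposition 3.2 and Theorem 4.2. ∎

## 5. Zero-one law and disjointness

**Theorem 5.1.** *Let $A\subset\widetilde\Omega$ be a Borel set that is invariant under moving finitely many particles within their half-lines. Then $M_{u,t}(A)\in\{0,1\}$. In particular, every event determined by the germ of the configuration at the origin is trivial.*

*Proof.* For each window $W$, the indicator of $A$ depends only on $\omega^W$ and the two particle numbers in $W$. If $0<M_{u,t}(A)<1$, conditioning on $A$ and on its complement would give two different tempered Gibbs states. This contradicts the extremality of $M_{u,t}$. ∎

*Proof of Theorem 1.4(ii).* By Proposition 3.3 and part (i), it suffices to count the particles under $M_{u,t}$.

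If $t$ is degenerate, then some $P_\lambda$ vanishes almost surely, by (1.1). So there are only finitely many positive particles.

Let $t$ be nondegenerate. By Theorem 5.1, the total numbers of particles of the two signs are almost surely constant. If both were finite, some $P_\lambda$ would vanish almost surely, contrary to (1.1). If exactly one were infinite, then
$$|\operatorname{Re}G_\varepsilon|=\Bigl|\sum_{x\in\omega}q(x)\frac{x^2}{x^2+\varepsilon^2}\Bigr|\to\infty\qquad(\varepsilon\to0),$$
contrary to Proposition 2.4. ∎

The next theorem compares z-measures with possibly different fields. For $\theta=1$ and $z'=\bar z$ it is proved in [KOV].

**Theorem 5.2.** *Let $(z_1,z_1')$ be nondegenerate, and let $(z_2,z_2')$ be admissible with $t_2>0$. Suppose that they differ as unordered pairs. Then $\underline M[z_1,z_1']$ and $\underline M[z_2,z_2']$ are mutually singular, and hence so are $M[z_1,z_1']$ and $M[z_2,z_2']$.*

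*Proof.* Write the Pieri rule as $p_1P_\lambda=\sum\varkappa(\lambda,\lambda+\square)P_{\lambda+\square}$. A measure on $\Omega$ defines a measure on infinite growing sequences of Young diagrams. An initial segment ending at $\lambda$ has mass $\int P_\lambda$ times the product of the $\varkappa$ along the segment. This construction preserves total mass and domination of measures. So it suffices to show that the two resulting path measures $\mathbb P_1,\mathbb P_2$ are singular.

By Proposition 1.1, under $\mathbb P_k$ an addable box of content $c$ is added to a diagram $\lambda$ of size $n$ with probability
$$\varkappa(\lambda,\lambda+\square)\,\frac{H'(\lambda)}{H'(\lambda+\square)}\cdot\frac{(z_k+c)(z_k'+c)}{t_k+n}.$$
Fix the box $(i,j)$. The product formula for $\varkappa$ in [BO, §1] has $i-1$ factors, each at least $(1+\theta)^{-1}$. In $H'$ only $i+j-2$ factors change, each by a bounded ratio, and one new factor $\theta$ appears. So under $\mathbb P_1$ the probability above is at least $C_{ij}/(t_1+n)$, with $C_{ij}>0$. The sum of these bounds over $n$ diverges. By induction on $i+j$, every box is eventually added, $\mathbb P_1$-almost surely.

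The likelihood ratio $L_n$ of $\mathbb P_2$ to $\mathbb P_1$ on the first $n$ steps is a nonnegative $\mathbb P_1$-martingale. It satisfies
$$L_{n+1}=L_n\,R(c)\,\frac{t_1+n}{t_2+n},\qquad R(c)=\frac{(z_2+c)(z_2'+c)}{(z_1+c)(z_1'+c)} .$$
Since $R\not\equiv1$, the function $|R-1|$ is bounded away from zero on some interval $[a,a+1]$ with $a>0$. Every row contains a box with content in this interval. Hence $L_n$ cannot converge to a positive limit. So $L_n\to0$ almost surely under $\mathbb P_1$, which means that $\mathbb P_1\perp\mathbb P_2$. ∎

## 6. Charge rigidity and the equation of state

In this section $(z,z')$ is nondegenerate. Then so are $(z-\theta,z'-\theta)$ and $(z+1,z'+1)$. The classification tells us what happens when a particle is removed.

**Proposition 6.1.** *Let $q=1$ or $q=-1/\theta$, and let $x$ range over the corresponding half-line. There is a constant $C_q(z,z')\ge0$ such that, for all Borel $F\ge0$,*
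$$\int\sum_{x\in\omega}F(x,\omega\setminus x)\,M[z,z'](d\omega)=C_q(z,z')\iint F(x,\omega)\,\rho_u(x\mid\omega)\,dx\;M[z-\theta q,z'-\theta q](d\omega).$$

*Proof.* Restrict $x$ to a window $W$. By Definition 1.2 and (1.3), the left side equals
$$\iint F(x,\omega)\,\rho_u(x\mid\omega)\,dx\,\mathcal N(d\omega),$$
where $\mathcal N$ satisfies the Gibbs condition in $W$ with field $u-2\theta q$. Since $\rho_u(x\mid\omega)>0$ for almost all $x$, comparing two windows shows that $\mathcal N$ does not depend on $W$. So $\mathcal N$ is a tempered Gibbs measure.

The measure $\mathcal N$ is finite on $\{\delta\le R\}$. Indeed, for large $L$, the weight $\rho_u(x\mid\omega)$ is bounded below when $\delta(\omega)\le R$ and $L<|x|<2L$. The expected number of particles in this range is finite.

The measure $e^\delta M[z,z']$ is homogeneous of degree $t$ under dilations. The kernel $e^{qx}\rho_u(x\mid\omega)\,dx$ is homogeneous of degree $qu-\theta q^2$. Hence $e^\delta\mathcal N$ is homogeneous of degree
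$$t'=t-qu+\theta q^2=(z-\theta q)(z'-\theta q)/\theta>0 .$$
So $\mathcal N$ is finite, and its $\delta$-marginal is a multiple of the gamma law with parameter $t'$. By Theorem 1.4, $\mathcal N$ is a multiple of $M_{u-2\theta q,\,t'}$. ∎

**Lemma 6.2.** *We have*
$$C_1(z,z')=\frac{\Gamma(\theta)}{\Gamma(z)\Gamma(z')},\qquad C_{-1/\theta}(z,z')=\frac{\theta^{(u+1)/\theta}\,\Gamma(1/\theta)}{\Gamma(-z/\theta)\Gamma(-z'/\theta)} .$$

For integer $\theta$, the first constant agrees with [BO, Theorem 5.5].

*Proof.* Take $q=1$, so that $t'=t-u+\theta$. By (1.1), as $n\to\infty$,
$$\int_\Omega P_{(n)}\,d\underline M[z,z']=\frac{(z)_n(z')_n}{(t)_n(\theta)_n}\sim\frac{\Gamma(t)\Gamma(\theta)}{\Gamma(z)\Gamma(z')}\,n^{-t'} .\tag{6.1}$$

We evaluate the same integral in another way. Restrict Proposition 6.1 to $x>\delta(\omega)$ and pass to polar coordinates. We find that on $\Omega$ the variable $\sigma=1-\alpha_1$ has density
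$$C_1\frac{\Gamma(t)}{\Gamma(t')}\,\sigma^{t'-1}\bigl(1+O(\sigma)\bigr),\qquad 0<\sigma\le\tfrac13 .$$
Next we use the generating series
$$\sum_n\frac{(\theta)_n}{n!}P_{(n)}(\omega)\,\xi^n=e^{\theta\gamma\xi}\prod_i\frac{1+\theta\beta_i\xi}{(1-\alpha_i\xi)^\theta}.$$
For $\sigma\ge\frac13$, Cauchy's estimate on $|\xi|=\frac54$ shows that $P_{(n)}$ is exponentially small, uniformly in $\omega$. For $\sigma\le\frac13$ we write
$$P_{(n)}(\omega)=\sum_{k=0}^n\binom nk\frac{(\theta)_k(\theta)_{n-k}}{(\theta)_n}\,\alpha_1^{n-k}P_{(k)}(\omega\setminus\alpha_1).$$
The coefficients are $O((k+1)^\theta)$ uniformly in $n$, and $0\le P_{(k)}(\omega\setminus\alpha_1)\le\sigma^k$. Hence $P_{(n)}(\omega)=(1-\sigma)^n(1+O(\sigma))$.

So the integral is asymptotic to $C_1\Gamma(t)n^{-t'}$, and comparison with (6.1) gives $C_1$. The second formula follows from the symmetry in Proposition 1.1. The power of $\theta$ comes from the substitution $x=-\theta\beta$. ∎

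**Theorem 6.3.** *Let $\omega$ have law $M[z,z']$, and let $W$ be a window.*

*(i) The total charge in $W$ is almost surely a function of $\omega^W$. If $\theta$ is irrational, so are the numbers $m$ and $n$ of positive and negative particles in $W$.*

*(ii) Let $\theta=r/s$ in lowest terms. Let $(m_0,n_0)$ be the smallest pair of nonnegative integers with the charge prescribed by $\omega^W$. Given $\omega^W$, every pair $(m_0+ks,\,n_0+kr)$ with $k\ge0$ occurs. The conditional law of the increasingly ordered particles in $W$ is proportional to*
$$\sum_{k\ge0}\zeta^k\,\rho_u(\mathbf x\mid\omega^W)\,d\mathbf x ,$$
*where the $k$th term lives on configurations with these particle numbers, and*
$$\zeta=\frac{\Gamma(\theta)^s\,\Gamma(1/\theta)^r}{\theta^{rs}K^2}\,\sin(\pi sz)\sin(\pi sz'),\qquad K=\pi s\prod_{j=1}^{s-1}\Gamma(-j\theta)\prod_{k=1}^r\Gamma(k/\theta).\tag{6.2}$$

*Proof.* Iterate Proposition 6.1, using (1.3). On the event that $W$ contains $m$ positive and $n$ negative particles, the law of $(\omega^W,\mathbf x)$ is
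$$C_{m,n}(z,z')\,\rho_u(\mathbf x\mid\omega')\,d\mathbf x\;M[z-\theta Q,z'-\theta Q](d\omega'),\qquad Q=m-n/\theta,\tag{6.3}$$
restricted to $\omega'$ with no particles in $W$. Here $C_{m,n}>0$ is a product of constants from Lemma 6.2.

By Theorem 5.2, the countably many measures $M[z-\theta Q,z'-\theta Q]$ are pairwise singular. So $\omega^W$ determines $Q$. For irrational $\theta$, the charge $Q$ determines $(m,n)$. This proves (i).

For $\theta=r/s$, the pairs with equal charge differ by multiples of $(s,r)$. Moreover,
$$C_{m+s,n+r}(z,z')=C_{m,n}(z,z')\,C_{s,r}(z-\theta Q,z'-\theta Q).$$
Expression (6.2) is invariant under simultaneous shifts of $z,z'$ by $s^{-1}\mathbb Z$. In view of (6.3), it remains to show that $C_{s,r}=\zeta$.

Removing first $s$ positive and then $r$ negative particles, we get
$$C_{s,r}(z,z')=\frac{\Gamma(\theta)^s\,\Gamma(1/\theta)^r\,\theta^{s(u-r)}}{A(z)A(z')},\qquad A(z)=\prod_{j=0}^{s-1}\Gamma(z-j\theta)\prod_{k=1}^r\Gamma\Bigl(\frac{k-z}{\theta}\Bigr).$$
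Each point of $s^{-1}\mathbb Z$ has a unique form $j\theta+l$ with $0\le j<s$ and $l\in\mathbb Z$. It is a simple pole of the first product if $l\le0$, and of the second product if $l\ge1$. There are no other poles. Also $A(z+1)=(-\theta)^sA(z)$.

Hence $\theta^{-sz}A(z)\sin(\pi sz)$ is entire and has period $1$. By Stirling's formula it grows at most polynomially in a vertical strip, so it is constant. Its value at $z=0$ is $K$. Substituting, we obtain (6.2). ∎

**Remark 6.4.** In the coordinate $-\log|x|$, a dilation displaces the gas against the soft wall $e^{-qx}$. The mean force on the wall is $\mathbb E\delta=t$, so $t=zz'/\theta$ plays the role of the pressure. Formula (6.2) is then the equation of state:
$$\zeta=\mathrm{const}(\theta)\cdot\Bigl(\cosh\bigl(\pi s\sqrt{4\theta t-u^2}\bigr)-\cos(\pi su)\Bigr).$$
For fixed $u$, this is an increasing bijection from the nondegenerate values of $t$ onto $(0,\infty)$. The complementary series describes low activity and the principal series describes high activity. They meet at $z=z'$.
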